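\documentclass[11pt]{article}
\usepackage{fullpage,latexsym,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\sc Proof}: }
\newcommand{\epf}{\ $\Box$\bigskip}

\begin{document}

\begin{center}
{\Large\bf Twist and the formation of horseshoes in the H\'enon family}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
Let $f$ be a real quadratic H\'enon map. We prove that, whatever the
parameters, $f$ folds and twists the plane only in ways that are present in
Smale's horseshoe. The sequence of left and right folds in the $n$-th image
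of a line is obtained from that of the horseshoe by cancelling adjacent
opposite folds. The oriented saddles of $f$ embed in those of the horseshoe,
each keeping its period and the rate $\rho$ at which the derivative rotates
along it. If $f$ preserves orientation, every invariant measure has entropy
at most $-\rho\log\rho-(1-\rho)\log(1-\rho)$, and equality for a single
measure of positive entropy forces $f$ to have the full topological entropy
$\log 2$. The proofs follow the winding of complex orbits around the real
plane.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In dimension 1 there is a simple limit to what can happen as a family of
unimodal maps becomes chaotic. Every pattern of orbits that appears is
already present in the full map $x\mapsto 2-x^2$, and kneading theory
\cite{MT} tells which patterns a given map has. In dimension 2 the role of
the quadratic family is played by the H\'enon family
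\[
f(x,y)=f_{a,b}(x,y)=(a-x^2-by,\;x),\qquad b\ne0,
\]
which has no bounded orbits when $a$ is very negative and is a horseshoe
when $a$ is large. The Pruning Front Conjecture of Cvitanovi\'c, Gunaratne
and Procaccia \cite{CGP} proposes that the maps in between are partially
formed horseshoes. De Carvalho \cite{dC} constructed the isotopies which
give these words a meaning, and de Carvalho and Hall \cite{dCH} used them to
state the conjecture precisely.

Ishii \cite{I} proved a symbolic version for the piecewise affine Lozi maps.
For H\'enon maps, Mendoza \cite{Me} proved the conjecture on two open sets
of hyperbolic parameters, and Boro\'nski and \v{S}timac \cite{BoS} proved a
symbolic version for the strongly dissipative Wang--Young parameters. For
arbitrary parameters there is no critical point from which to define
itineraries, and orbits are destroyed as well as created when $a$ increases
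\cite{KKY}. To our knowledge, the only bounds by the horseshoe known for all
parameters are those of Friedland and Milnor \cite{FM}, which come from the
degree: $f^n$ has at most $2^n$ fixed points and the entropy is at most
$\log2$. These limit the amount of dynamics but not its shape.

In this work we bound the shape, for all parameters. What we keep track of
is {\em twist}, the number of half turns made by tangent vectors. In the
orientation preserving horseshoe a vector makes one half turn for each
symbol $1$ in the itinerary. The Main Theorem (Theorem~\ref{main}) says the
following.

\begin{description}
\item[Folds.] The image of a non-vertical line under $f^n$ turns left or
right at each of its folds. The sequence of these turns is obtained from the
corresponding sequence for the horseshoe by straightening zigzags.

\item[Saddles.] The saddle periodic points of $f$, each taken with an
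orientation of its unstable direction, embed in those of the horseshoe. The
embedding commutes with the dynamics and preserves the mean twist $\rho$.
The orbits it misses are accounted for exactly by the non-real periodic
orbits of $f$.

\item[Entropy.] If $b>0$, every invariant probability measure $\mu$
satisfies
\[
h_\mu(f)\le H(\rho(\mu)),\qquad H(\rho)=-\rho\log\rho-(1-\rho)\log(1-\rho).
\]
The horseshoe attains equality for every $\rho\in[0,1]$. If the topological
entropy of $f$ is less than $\log2$, the inequality is strict for every
measure of positive entropy.
\end{description}

No hyperbolicity is assumed and the Jacobian need not be small. In
particular, area preserving maps and maps with infinitely many sinks are
included. The Friedland--Milnor bound is the top of the graph of $H$. The
last statement says that no point of that graph with $0<\rho<1$ is reached
before the entropy is maximal, a situation described in \cite{BLS,BS}.

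These results do not decide the Pruning Front Conjecture. We control the
order and direction of the folds along a curve, but not the order in which
its layers are stacked. For the same reason, we do not claim that the
embedding of saddles preserves braid types (see \cite{dCHH} for that
question).

The proofs start from one observation. The imaginary part of a complex orbit
of $f$ is carried along by real matrices of the same form as $Df$. Twist
therefore makes sense for complex orbits, where it measures winding around
$\R^2$ in $\C^2$. It can then be transported through the complex domain,
either to infinity or to large values of $a$, and in both places one finds
the horseshoe.

Several of the other ideas are borrowed. The mean twist is Ruelle's rotation
number \cite{R}, and its relation to sign changes is familiar from the work
of Mather \cite{Ma} and Angenent \cite{A} on twist maps. Cutting the half
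plane along the curves where a real polynomial is real is the method of nets
of Eremenko and Gabrielov \cite{EG}. Real and complex fixed point indices
are compared, without twist, in \cite{DK}. The shadowing argument is
Katok's \cite{K}, and gaining entropy from rare excursions is a standard way
of showing that equilibrium states have full support.

Section 1 lists the known results we use. In Section 2 we define twist.
Sections 3 and 4 treat folds and saddles, and are independent of each other.
Section 5 contains shadowing estimates, which are needed only for the strict
inequality. The Main Theorem is proved in Section 6. Section 7 gives three
examples, the last of which concerns maps of higher degree.

\section{Preliminaries}

The parameters $a,b$ are always real, and we let $f$ act on $\C^2$ as well
as on $\R^2$. The inverse of $f_{a,b}$ is linearly conjugate to a H\'enon
map with Jacobian $1/b$, so we adopt the following

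\bigskip
\noindent{\sc Convention}: $0<|b|\le1$, and $\beta=\pm1$ is the sign of $b$.
Measures are $f$-invariant Borel probability measures on $\R^2$. We write
$h_{\rm top}(f)$ for the topological entropy of $f$ on its set of bounded
real orbits.

\begin{theorem}[Friedland--Milnor \cite{FM}]\label{fm}
The set $K$ of points of $\C^2$ with bounded orbit is compact, is bounded
locally uniformly in the parameters, and contains every recurrent point. The
map $f^n$ has $2^n$ fixed points in $\C^2$, counted with multiplicity.
\end{theorem}

\begin{theorem}[Devaney--Nitecki \cite{DN}]\label{dn}
For fixed $b$ and all large $a$, the bounded real orbits form a hyperbolic
horseshoe contained in $\{|x|>1\}$. Writing $0$ for $x<0$ and $1$ for $x>0$
conjugates it to the full $2$-shift.
\end{theorem}

We denote such a map by $F$ and call it {\em the horseshoe}. By
Theorem~\ref{fm}, all its periodic points in $\C^2$ are real saddles.

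The {\em unimodal order} on binary words of length $n$ is defined by
$s\lhd s'$ if $s_1+\dots+s_k$ is even, where $k$ is the first place at which
$s$ and $s'$ differ. It is the order, from left to right, of the itineraries
of the $2^n$ intervals of monotonicity of the $n$-th iterate of $2-x^2$ on
$[-2,2]$. It is also the order of the vertical strips of the horseshoe.

\begin{theorem}[Bedford--Lyubich--Smillie {\cite[Sections 9 and 10]{BLS}}]
\label{bls}
There is a compact set $J^*\subset K$ such that, for every saddle periodic
point $q$, the transverse homoclinic points of $q$ in $\C^2$ form a dense
subset of $J^*$. The conditions $J^*\subset\R^2$, $K\subset\R^2$ and
$h_{\rm top}(f)=\log2$ are equivalent.
\end{theorem}

\begin{theorem}[Katok \cite{K,KM}]\label{katok}
Let $\mu$ be an ergodic measure with entropy $h>0$, and let $\delta,c>0$.
\begin{description}
\item[(i)] There is $\eta>0$ such that, for all large $n$, every set of
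measure at least $c$ contains an $(n,\eta)$-separated set with at least
$e^{n(h-\delta)}$ elements.
\item[(ii)] Given a weak$^*$ neighborhood of $\mu$, there is a hyperbolic
set $\Lambda\subset\R^2$, conjugate to a subshift of finite type of entropy
greater than $h-\delta$, all of whose invariant measures lie in that
neighborhood.
\end{description}
\end{theorem}

\section{Twist}

For $u\in\R$ let
\[
A_u=\begin{pmatrix}-2u&-b\\1&0\end{pmatrix},
\]
so that $Df(x,y)=A_x$ at real points. Here is the observation mentioned in
the introduction.

\begin{lem}\label{key}
For every $z=(x,y)\in\C^2$ we have $\im f(z)=A_{\re x}\,\im z$.
\end{lem}

\pf $\im(a-x^2-by)=-2\re x\,\im x-b\im y$.\epf

The matrix $A_u$ maps the right half plane onto the upper half plane. Its
action on rays therefore has a unique lift $T_u:\R\to\R$ to the line of
angles which maps $[-\pi/2,\pi/2]$ onto $[0,\pi]$. This lift is continuous
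in $u$ and satisfies $T_u(\phi+\pi)=T_u(\phi)+\beta\pi$.

\bigskip
\noindent{\sc Notation}: For $z\in\C^2$ let $x_k$ be the first coordinate of
$f^{k-1}(z)$, let $u_k=\re x_k$, and put
\[
A^n_z=A_{u_n}\cdots A_{u_1},\qquad T^n_z=T_{u_n}\circ\dots\circ T_{u_1}.
\]
Thus $\im f^n(z)=A^n_z\im z$, and $A^n_z=Df^n(z)$ if $z$ is real. The {\em
twist of a word} $s=s_1\dots s_n$ is
\[
\tau(s)=\sum_{k=1}^n\beta^{\,n-k}s_k .
\]
When $b>0$ this is the number of $1$'s in $s$.

\begin{lem}\label{signs}
Let $(v_{k+1},v_k)=A^k_z(v_1,v_0)$ be real vectors, with $v_1>0$ and
$v_2,\dots,v_{n+1}\neq0$. Let $\phi\in(-\pi/2,\pi/2)$ be the angle of
$(v_1,v_0)$. Put $s_k=1$ if $v_kv_{k+1}<0$ and $s_k=0$ otherwise. Then
$|T^n_z(\phi)-\pi\tau(s)|<\pi/2$.
\end{lem}

\pf Suppose $T^{k-1}_z(\phi)=j\pi+\psi$ with $j\in\Z$ and $|\psi|<\pi/2$.
Then $T^k_z(\phi)=\beta j\pi+T_{u_k}(\psi)$. Here $T_{u_k}(\psi)\in(0,\pi)$
is the angle of $(v_{k+1}/v_k,1)$, so it differs from $s_k\pi$ by less than
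$\pi/2$. The lemma follows by induction.\epf

If $f^n(z)=z$, then $T^{2n}_z$ is an increasing homeomorphism commuting with
$\phi\mapsto\phi+\pi$, so it has a translation number.

\begin{defn}
The {\em mean twist} $\rho(z)$ of a periodic point $z\in\C^2$ is the
translation number of $T^{2n}_z$ divided by $2n\pi$, where $n$ is any period
of $z$.
\end{defn}

Conjugating by $T_{u_1}$ shows that $\rho(f(z))=\beta\rho(z)$.

\begin{prop}\label{rho}
Let $f^n(z)=z$.
\begin{description}
\item[(i)] For fixed $b$ and $n$, $\rho(z)$ is a continuous function of
$(u_1,\dots,u_n)$.
\item[(ii)] If $z$ is not real, or if $z$ is real and $Df^n(z)$ has a real
eigenvalue, then $2n\rho(z)\in\Z$.
\item[(iii)] If $f=F$ and $z$ has itinerary $s=s_1\dots s_n$, then
$\rho(z)=\tau(ss)/2n$, and the unstable eigenvalue of $DF^n(z)$ has the sign
of $(-1)^{\tau(s)}$.
\end{description}
\end{prop}

\pf Translation numbers depend continuously on the map, which gives (i).

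In both cases of (ii) the matrix $A^n_z$ has a real eigenvector. In the
first case it is $\im z$, by Lemma~\ref{key}. The map $T^{2n}_z$ moves the
angle of this vector by a multiple of $\pi$.

For (iii), recall that $|x_k|>1\ge|b|$. The recurrence
$v_{k+1}=-2x_kv_k-bv_{k-1}$ therefore preserves and expands the cone
$|v_k|\ge|v_{k-1}|$, which contains the unstable direction. In this cone
$v_kv_{k+1}<0$ exactly when $x_k>0$. Now apply Lemma~\ref{signs}.\epf

For the rest of this section let $b>0$, and put $\Theta_n(z)=T^n_z(0)/\pi$.
By induction $0\le\Theta_n\le n$. The displacement $T^n_z(\phi)-\phi$ varies
by less than $\pi$ as $\phi$ varies, so
\begin{equation}\label{add}
|\Theta_{n+m}(z)-\Theta_n(z)-\Theta_m(f^n(z))|<1 .
\end{equation}

\begin{defn}
The {\em mean twist} of a measure $\mu$ is
$\rho(\mu)=\lim_{n}\frac1n\int\Theta_n\,d\mu\in[0,1]$.
\end{defn}

By (\ref{add}) the limit exists and differs from its $n$-th term by at most
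$1/n$. All measures are carried by the compact set $K\cap\R^2$, so
$\rho(\mu)$ is an affine, weak$^*$ continuous function of $\mu$. If $\mu$ is
ergodic, then $\Theta_n/n\to\rho(\mu)$ almost everywhere, by the subadditive
ergodic theorem. If $f^n(z)=z$, then $|\Theta_n(z)-n\rho(z)|\le1$, so the
two definitions agree on real periodic orbits.

For the horseshoe, the proof of Proposition~\ref{rho}(iii) shows that
$\rho(\mu)$ is the frequency of the symbol $1$. Its Bernoulli measures
therefore satisfy $h_\mu=H(\rho(\mu))$.

\section{Folds and Faces}

Fix $n\ge1$, a non-vertical real line $\ell$ with parametrization
$z(t)=(t,\alpha t+\gamma)$, and a real number $\kappa$. We look at the curve
$f^n(z(t))=(x_{n+1}(t),x_n(t))$ through the polynomial
\[
P(t)=x_{n+1}(t)-\kappa x_n(t),
\]
which has degree $2^n$. The reader may take $\kappa=0$ everywhere except in
Corollary~\ref{embed}. The {\em laps} of the curve are the maximal real
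intervals on which $P$ is monotone, and its {\em folds} are their common
endpoints.

For $t\in\C$ define continuous real functions
\[
\Phi(t)=T^n_{z(t)}(\arctan\alpha),\qquad
V(t)=(1,-\kappa)\cdot A^n_{z(t)}(1,\alpha).
\]
By the chain rule and Lemma~\ref{key},
\begin{equation}\label{V}
V(t)=P'(t)\ \text{ for } t\in\R,\qquad
\im P(t)=V(t)\im t\ \text{ for } t\in\C .
\end{equation}
Let $\phi_\kappa\in(0,\pi)$ be the angle of $(\kappa,1)$. Then $V(t)=0$
exactly when $\Phi(t)\in\phi_\kappa+\pi\Z$.

\begin{defn}
If $V(t)\ne0$, the {\em twist} of $t$ is the integer $j(t)$ for which
\[
\phi_\kappa-\pi<\Phi(t)-j(t)\pi<\phi_\kappa .
\]
\end{defn}

For real $t$ this is the number of half turns made by the tangent to $\ell$
in $n$ iterations. The function $j$ is locally constant on $\{V\ne0\}$, and
$V$ has the sign of $(-1)^j$. Near a zero of $V$ it takes at most two
values, which are consecutive. Hence $j$ is constant on each lap and changes
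by $\pm1$ at each fold. The curve turns left where $j$ increases and right
where $j$ decreases. We record these turns, in order of increasing $t$, as a
word in $L$ and $R$, called the {\em folding sequence} of $f^n(\ell)$.

Let $D=\{|t|\le R_0,\ \im t\ge0\}$ be a large half disk and let $\Gamma$ be
its semicircle. A {\em face} is a connected component of $D\cap\{V\ne0\}$.
The twist is constant on each face. Faces are open in $D$, so two points of
$\partial D$ in the same face are joined by a cross-cut of $D$ lying in that
face.

\begin{prop}\label{faces}
Every face meets $\Gamma$, and no face meets two different laps.
\end{prop}

\pf Let $U$ be the part of a face which lies in the interior of $D$. If the
face misses $\Gamma$, every boundary point of $U$ is real or is a zero of
$V$. By (\ref{V}) the harmonic function $\im P$ vanishes on $\partial U$,
and hence on $U$. This contradicts $V\ne0$.

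Now let $t<t'$ be real points of one face, on which $V>0$, say. Join them by
a cross-cut in the face, and let $U$ be the Jordan domain which it bounds
together with $[t,t']$. We have $\im P\ge0$ on $\partial U$, so $\im P>0$ in
$U$. For each $c\in(t,t')$, the domain $U$ contains a small half disk
centered at $c$. If $c$ were a critical point of $P$, then $\im P$ would
take both signs in that half disk. So $P$ is monotone on $[t,t']$.\epf

\begin{prop}\label{infty}
For large $R_0$, the set $\Gamma\cap\{V\ne0\}$ consists of $2^n$ arcs. The
$l$-th arc from the left has the same twist as the $l$-th word of length $n$
in the unimodal order.
\end{prop}

\pf Once all the zeros of $P$ lie in $|t|<R_0$, the argument of $P$ is
strictly monotone along $\Gamma$, with total variation $2^n\pi$, and
$P'(\pm R_0)\ne0$. Thus $V$ has exactly $2^n-1$ zeros on $\Gamma$.

Put $\theta_l=\pi(l-\frac12)2^{-n}$ and $t_l=-R_0e^{-i\theta_l}$ for
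$1\le l\le2^n$. We have $x_1=t$, and $x_k$ has leading term $-t^{2^{k-1}}$
for $k\ge2$. Therefore, as $R_0\to\infty$,
\[
v_k:=\im x_k(t_l)=R_0^{2^{k-1}}\bigl(\sin(2^{k-1}\theta_l)+o(1)\bigr),
\qquad 1\le k\le n+1,
\]
and none of these sines is zero. In particular $V(t_l)$ has the sign of
$(-1)^{l-1}$, so $t_l$ lies in the $l$-th arc.

Furthermore $v_kv_{k+1}<0$ exactly when $-2\cos(2^{k-1}\theta_l)>0$. The map
$2-x^2$ sends $-2\cos\theta$ to $-2\cos2\theta$. So the word $s$ of sign
changes is the itinerary of $-2\cos\theta_l$ under this map, which is the
$l$-th word. By Lemmas~\ref{key} and \ref{signs},
$|\Phi(t_l)-\pi\tau(s)|<\pi/2$. Since $v_n/v_{n+1}\to0$, in fact
$\Phi(t_l)\to\pi\tau(s)$. Hence $j(t_l)=\tau(s)$.\epf

\begin{theorem}\label{laps}
Let $I_1,\dots,I_m$ be the laps of $f^n(\ell)$, from left to right. There
are words
\[
0\dots0=w_1\lhd w_2\lhd\dots\lhd w_m=10\dots0
\]
of length $n$ such that $I_i$ has twist $\tau(w_i)$. In particular, if $b>0$
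then at most $\binom nj$ laps have twist $j$.
\end{theorem}

\pf Choose a non-critical point $c_i$ in each $I_i$, with $c_1$ to the left
and $c_m$ to the right of all real critical points of $P$. Then take $R_0$
large. By Proposition~\ref{faces} the $c_i$ lie in different faces, and each
is joined to $\Gamma$ by a cross-cut in its face. These cross-cuts are
disjoint, so their endpoints on $\Gamma$ are in the same order as the $c_i$.

Each arc of Proposition~\ref{infty} lies in a single face, so the endpoints
are in different arcs. We may take the first and last arcs for $c_1$ and
$c_m$, since these contain $-R_0$ and $R_0$. Let $w_i$ be the word of the
arc reached from $c_i$.\epf

The image of the $x$-axis under $F^n$ crosses the $y$-axis $2^n$ times, so
it has $2^n$ laps and uses every word. Its folding sequence lists the
successive changes of $\tau$ along the unimodal order. We call it the {\em
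folding sequence of the horseshoe}.

\begin{cor}\label{cancel}
The folding sequence of $f^n(\ell)$ is obtained from that of the horseshoe
by repeatedly deleting an adjacent pair $LR$ or $RL$.
\end{cor}

\pf Count $L$ as $+1$ and $R$ as $-1$. The part of the horseshoe sequence
between $w_i$ and $w_{i+1}$ has sum $\tau(w_{i+1})-\tau(w_i)=\pm1$. Deleting
adjacent opposite letters reduces it to one letter, which is the $i$-th fold
of $f^n(\ell)$.\epf

Theorem~\ref{laps} also applies to horseshoes of iterates of $f$. Let $Q$ be
a parallelogram with horizontal top and bottom, and let $g=f^n$, with $n$
even if $b<0$. Suppose that disjoint strips $Q_1,\dots,Q_m\subset Q$, joining
the bottom to the top and listed from left to right, are mapped by $g$ onto
strips joining the two sides of $Q$, with sides going into sides. Suppose
also that the usual cone conditions hold. That is, on the $Q_i$ the
derivative $Dg$ preserves and expands a constant cone containing the
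horizontal direction, and on their images $Dg^{-1}$ preserves and expands a
disjoint cone containing the direction of the sides.

\begin{cor}\label{embed}
There are words $w_1\lhd\dots\lhd w_m$ of length $n$ such that replacing
each symbol $i$ by $w_i$ embeds the maximal invariant set of $g$ in
$\bigcup Q_i$ into the horseshoe. The embedding conjugates $g$ to $F^n$. It
preserves the order along local unstable manifolds and the mean twist of
every periodic point.
\end{cor}

\pf Let $\ell$ contain the bottom of $Q$, and let $(\kappa,1)$ be parallel
to the sides. Then $P$ maps each interval $\ell\cap Q_i$ monotonically onto
one and the same interval, so these intervals lie in different laps. Let
$w_i$ be the words given by Theorem~\ref{laps}.

The horizontal cone lifts to an interval $W$ of angles with
$0\in W\subset(\phi_\kappa-\pi,\phi_\kappa)$. Since $Q_i$ is connected,
$T^n_z(W)\subset W+\pi\tau(w_i)$ for every $z\in Q_i$. With
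Proposition~\ref{rho}(iii) this gives the statement on mean twists. It also
shows that $g$ reverses the horizontal direction on $Q_i$ exactly when $w_i$
has an odd number of $1$'s, which gives the statement on order.\epf

\section{Saddles}

\begin{defn}
An {\em oriented saddle} of $f$ is a real saddle periodic point together
with one of the two rays of its unstable direction. We write $S(f)$ for the
set of oriented saddles and $\hat f$ for the permutation of $S(f)$ induced
by $f$ and $Df$.
\end{defn}

Since $|b|\le1$, a real fixed point $z$ of $f^n$ carries two fixed points of
$\hat f^n$ if $Df^n(z)$ has a real eigenvalue greater than $1$, and none
otherwise. The first case occurs exactly when $\det(I-Df^n(z))<0$.

Fix $b$ and $n$. For a fixed point $z\in\C^2$ of $f^n$, let $m(z)\ge1$ be
its multiplicity, that is, its fixed point index in $\C^2$. Let $i(z)$ be
its fixed point index in $\R^2$ if $z$ is real, and let $i(z)=0$ otherwise.
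We call $m(z)-i(z)$ the {\em weight} of $z$. The weight of a simple fixed
point is $1$ if it is not real. If it is real, the weight is $2$ or $0$, and
equals the number of fixed points of $\hat f^n$ that it carries.

\begin{prop}\label{conserve}
For each $\omega\in\R$, the total weight of the fixed points of $f_{a,b}^n$
with mean twist $\omega$ does not depend on $a$.
\end{prop}

\pf A fixed point of non-zero weight is either non-real, or is real with an
eigenvalue in $[1,\infty)$. By Proposition~\ref{rho}(ii) its mean twist lies
in $\frac1{2n}\Z$.

Fix $a_0$ and surround the fixed points $z$ of $f^n_{a_0,b}$ by small
disjoint balls $U_z\subset\C^2$. We take $U_z$ disjoint from $\R^2$ when $z$
is not real. For $a$ close to $a_0$, all fixed points of $f^n_{a,b}$ lie in
these balls, by Theorem~\ref{fm}. Both fixed point indices are additive and
stable under perturbation, so the total weight in $U_z$ remains equal to the
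weight of $z$.

By Proposition~\ref{rho}(i), the mean twists of the fixed points in $U_z$
tend to $\rho(z)$ as $a\to a_0$. For the points of non-zero weight they
belong to $\frac1{2n}\Z$, so they are equal to $\rho(z)$ when $a$ is close
enough to $a_0$. The total weight with mean twist $\omega$ is therefore
locally constant in $a$.\epf

\begin{theorem}\label{saddles}
Fix $b$ and $n$. For all but finitely many $a$, and for every $\omega$, the
number of elements of $S(F)$ with least period $n$ and mean twist $\omega$
is equal to the number of such elements of $S(f)$ plus the number of such
periodic points of $f$ in $\C^2\setminus\R^2$.

For every $a$ there is an injection $S(f)\to S(F)$ which conjugates $\hat f$
to $\hat F$ and preserves mean twist.
\end{theorem}

\pf The complex values of $a$ for which $f^n$ has a multiple fixed point
form the projection of an algebraic set. This set is finite or cofinite in
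$\C$, and it is finite because it omits all large real $a$. For any other
real $a$, the fixed points of $f^d$ are simple for every divisor $d$ of $n$.
Proposition~\ref{conserve} then gives the stated equality for points fixed
by the $d$-th iterate. Induction over the divisors gives it for points of
least period $n$.

Saddles persist when $a$ is perturbed. They keep their least periods under
$\hat f$ and, by Proposition~\ref{rho}, their mean twists. So for every $a$,
$n$ and $\omega$, the set $S(f)$ has at most as many elements of least
period $n$ and mean twist $\omega$ as $S(F)$ has. Both $\hat f$ and $\hat F$
multiply $\rho$ by $\beta$, so the injection can be defined one orbit at a
time.\epf

\begin{cor}\label{binom}
Let $b>0$. For every $a$, the number of fixed points of $\hat f^n$ with mean
twist $j/n$, plus the number of non-real fixed points of $f^n$ with mean
twist $j/n$, is at most $2\binom nj$. Such points exist only when $j$ is an
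even integer.
\end{cor}

\pf By Proposition~\ref{rho}(iii), the count for $F$ is $2\binom nj$ when
$j$ is an even integer, and zero otherwise. By Proposition~\ref{conserve}
the count for $f$ is the same whenever all fixed points of $f^n$ are simple.
For the finitely many remaining $a$, note that saddles and non-real fixed
points both survive a small change of $a$ with the same mean twist.\epf

\section{Chains}

In this section $b>0$. The material is a version of Katok's shadowing lemma
\cite{K,KM}. We give the proofs because we need it in $\C^2$ and with
control of the twist.

\begin{defn}
For $\chi,\ep>0$ and $L\ge1$, the {\em block} $B(\chi,\ep,L)$ is the set of
$z\in K$ whose orbit has a $Df$-invariant splitting of $\C^2$ into two
complex lines, with projections $\pi^s$ and $\pi^u$, such that
\[
\|Df^m(f^k(z))\,\pi^s\|,\ \ \|Df^{-m}(f^k(z))\,\pi^u\|\ \le\
Le^{\ep|k|}e^{-\chi m}\qquad(k\in\Z,\ m\ge0).
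\]
\end{defn}

Fix a block $B$ with $\ep\le\chi/4$. The two lines consist of the vectors
which tend to zero in forward and in backward time. So the splitting is
unique, and it is real along real orbits. It follows that $B$ is compact and
that the splitting is continuous on $B$.

Along any orbit which meets $B$, define the norms
\[
|v|_z=\max\Bigl\{\sum_{m\ge0}e^{\chi m/2}|Df^m(z)\pi^sv|,\
\sum_{m\ge0}e^{\chi m/2}|Df^{-m}(z)\pi^uv|\Bigr\}.
\]
They are continuous on $B$. In these norms $Df$ contracts the stable line,
and $Df^{-1}$ contracts the unstable line, by a factor at most
$\lambda=e^{-\chi/2}$. Put
\[
C=L/(1-\lambda),\qquad G=1/(1-e^{-\chi/4}),\qquad C_0=4GC .
\]

\begin{defn}
An {\em $r$-chain} is a sequence $y_0,\dots,y_N$ together with a set $J$ of
{\em marked times}, containing $0$ and $N$, such that
\begin{description}
\item[(i)] $y_k=f(y_{k-1})$ if $k\notin J$;
\item[(ii)] $y_k\in B$ if $k\in J$;
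\item[(iii)] $f(y_{k-1})\in B$ and $|y_k-f(y_{k-1})|\le r$ if
$0<k\in J$.
\end{description}
The chain is {\em closed} if $y_N=y_0$. We write $d_k$ for the distance from
$k$ to $J$, and $|\cdot|_k$ for the norm at $y_k$.
\end{defn}

By the definition of the block,
\begin{equation}\label{norms}
\tfrac12|v|\le|v|_k\le Ce^{\ep d_k}|v| .
\end{equation}
Let $\Delta_k=Df(y_k)$ if $k+1\notin J$. If $k+1\in J$, let $\Delta_k$ be
$Df(y_k)$ followed by a linear map which carries the splitting and the norm
at $f(y_k)$ to those at $y_{k+1}$. By uniform continuity on $B$, we can
choose these maps so that they tend uniformly to the identity as $r\to0$.

Call a sequence of matrices $M_0,\dots,M_{N-1}$ {\em admissible} if
\[
\|M_k-Df(y_k)\|\le2C_0\,re^{-\chi d_k/4}.
\]
Since $\ep\le\chi/4$, (\ref{norms}) shows that an admissible sequence
satisfies
\begin{equation}\label{close}
|(M_k-\Delta_k)v|_{k+1}\le\theta(r)\,|v|_k ,
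\end{equation}
where $\theta(r)$ does not depend on the chain and tends to $0$ with $r$.

Let ${\cal C}^t_k$ be the cone $\{|\pi^sv|_k\le t\,|\pi^uv|_k\}$. The maps
$\Delta_k$ respect the splittings and have rates $\lambda$ and
$\lambda^{-1}$. Using (\ref{close}) we can therefore fix $r_0>0$ such that,
for $r\le r_0$, we have $2Ge^{\chi/4}\theta(r)\le1$ and every admissible
sequence has the following properties:
\begin{description}
\item[(a)] $M_k({\cal C}^t_k)\subset{\cal C}^t_{k+1}$ for $t=\frac12,1,2$;
\item[(b)] $|M_kv|_{k+1}\ge e^{\chi/4}|v|_k$ if $v\in{\cal C}^1_k$;
\item[(c)] $|M_kv|_{k+1}\le e^{-\chi/4}|v|_k$ if
$M_kv\notin{\cal C}^1_{k+1}$.
\end{description}
From now on $r\le r_0$.

\begin{prop}\label{shadow}
For every closed $r$-chain there is a point $z\in\C^2$ with $f^N(z)=z$ and
\[
|f^k(z)-y_k|\le C_0\,re^{-\chi d_k/4}\qquad(0\le k\le N).
\]
It is a saddle and belongs to $B(\chi/4,\ep,4C)$. It is real if the chain is
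real.
\end{prop}

\pf Extend the chain periodically. On $N$-periodic sequences $\xi$ of
vectors use the norm $\|\xi\|=\max_ke^{\chi d_k/4}|\xi_k|_k$. The points
$y_k+\xi_k$ form an orbit exactly when ${\cal L}\xi={\cal N}(\xi)$, where
\[
({\cal L}\xi)_{k+1}=\xi_{k+1}-\Delta_k\xi_k,\qquad
{\cal N}(\xi)_{k+1}=f(y_k+\xi_k)-y_{k+1}-\Delta_k\xi_k .
\]
The operator $\cal L$ is inverted by summing the stable components over the
past and the unstable components over the future. Since
$|d_{k+1}-d_k|\le1$, this gives
$\|{\cal L}^{-1}\|\le\sum_{m\ge0}\lambda^me^{\chi m/4}=G$.

We have $\|{\cal N}(0)\|\le Cr$. On the ball $\|\xi\|\le2GCr$ we have
$|\xi_k|\le C_0re^{-\chi d_k/4}$, so the matrices $Df(y_k+\xi_k)$ are
admissible. By (\ref{close}), $\cal N$ has Lipschitz constant at most
$e^{\chi/4}\theta(r)\le1/(2G)$ there. Thus ${\cal L}^{-1}{\cal N}$ is a
contraction of the ball, and its fixed point gives $z=y_0+\xi_0$. If the
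chain is real, uniqueness shows that $\xi=\bar\xi$.

By (a), $Df^N(z)$ has an eigenline in ${\cal C}^{1/2}_0$ and an eigenline in
the closure of the complement of ${\cal C}^2_0$, and their iterates stay in
the corresponding sets. The projections of this splitting have norm at most
$2$ in $|\cdot|_k$. Now (b), (c) and (\ref{norms}) show that
$z\in B(\chi/4,\ep,4C)$.\epf

\begin{prop}\label{segment}
Let $y_k=f^k(y)$, $0\le k\le N$, be a real orbit segment which is in $B$ at
the marked times.
\begin{description}
\item[(i)] If $z\in\C^2$ and $|f^k(z)-y_k|\le C_0re^{-\chi d_k/4}$ for
$0\le k<N$, then $|\Theta_N(z)-\Theta_N(y)|\le3$.
\item[(ii)] If $\zeta_k=f^k(y')-y_k$ satisfies
$|\zeta_k|\le2C_0re^{-\chi d_k/4}$ for $0\le k<N$, then
$|\zeta_k|\le2C\max\{|\zeta_0|,|\zeta_N|\}$ for $0\le k\le N$.
\end{description}
\end{prop}

\pf (i) Interpolate linearly between the factors of $A^N_y$ and those of
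$A^N_z$. All the intermediate sequences are real and admissible. By (a), the
image of a real unstable vector at $y$ never lies in the stable line at
$y_N$. Its lifted angle therefore changes by less than $\pi$ during the
interpolation. Replacing the initial angle by $0$ changes each of the two
displacements by less than $\pi$.

(ii) As $f$ is quadratic, $\zeta_{k+1}=Df(y_k+\zeta_k/2)\,\zeta_k$, and
these matrices are admissible. If $\zeta_k\in{\cal C}^1_k$, then
$|\zeta_k|_k\le|\zeta_N|_N$ by (a) and (b). Otherwise
$|\zeta_k|_k\le|\zeta_0|_0$ by (a) and (c). Now use (\ref{norms}).\epf

\section{The Proof of the Main Theorem}

Until the statement of the Main Theorem we keep $b>0$. We will use the bound
$\binom nj\le e^{nH(j/n)}$.

\begin{prop}\label{ineq}
Every ergodic measure $\mu$ satisfies $h_\mu(f)\le H(\rho(\mu))$.
\end{prop}

\pf We may assume $h=h_\mu(f)>0$. Let $\delta>0$. By
Theorem~\ref{katok}(ii) and the continuity of $\rho$, there is a hyperbolic
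set $\Lambda$ of entropy greater than $h-\delta$ whose periodic points all
have mean twist within $\delta$ of $\rho(\mu)$. The unstable rays at points
of $\Lambda$ form a double cover of $\Lambda$. This cover is again a
subshift of finite type, with the same entropy, so the upper exponential
growth rate of its periodic points exceeds $h-\delta$. These periodic points
are oriented saddles, and Corollary~\ref{binom} gives
\[
h-\delta\le\max\{H(\omega);\ \omega\in[0,1],\ |\omega-\rho(\mu)|\le\delta\}.
\]
Let $\delta\to0$.\epf

Corollary~\ref{binom} counts non-real orbits too. We will use this to make
the inequality strict, by inserting rare excursions into the complex domain
in typical real orbits.

\begin{lem}\label{excursion}
Suppose that $h_{\rm top}(f)<\log2$ and that $\mu$ is ergodic with positive
entropy. Then there are a block $B'$ as in Section 5, with constants $C'$,
$C_0'$ and $r_0'$, numbers $0<r'\le r_0'$ and $\delta_0>C_0'r'$, a set
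$X\subset B'\cap\R^2$ and an orbit segment $w_0,\dots,w_m$ in $\C^2$, such
that
\begin{description}
\item[(i)] $\mu(X)>0$ and $w_0,w_m\in B'$;
\item[(ii)] $X\cup\{w_0,w_m\}$ has diameter at most $r'$;
\item[(iii)] $|\im w_k|>2\delta_0$ for some $0<k<m$.
\end{description}
\end{lem}

\pf By Theorem~\ref{bls} we can choose $\delta_0>0$ such that
$|\im z|>2\delta_0$ for some $z\in J^*$. By Ruelle's inequality, $\mu$ has
one positive and one negative Lyapunov exponent. Let $\chi>0$ be smaller
than both in absolute value, and let $\ep=\chi/32$. By the Oseledets--Pesin
theorem \cite{KM}, some block $B=B(\chi,\ep,L)$ has positive measure. Let
$C,C_0,r_0$ be its constants and put
\[
B'=B(\chi/8,\ep,8C)\supset B .
\]
Choose $r'\le r_0'$ with $C_0'r'<\delta_0$, and then $r\le r_0$ with
$(C_0+1)r<r'/2$. Let $X\subset B\cap\R^2$ have positive measure and diameter
at most $r$.

An orbit segment from $X$ to $X$ gives a closed $r$-chain.
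Proposition~\ref{shadow} then yields a saddle $q\in B(\chi/4,\ep,4C)$ at
distance less than $r'/2$ from every point of $X$. By Theorem~\ref{bls}, $q$
has a transverse homoclinic point $w$ with $|\im w|>2\delta_0$.

The orbits of $q$ and $w$ form a compact hyperbolic set $Y$. Its only
invariant measure is carried by the orbit of $q$, whose exponents have
absolute value at least $\chi/4$. Hence $\|Df^i\pi^s\|$ and
$\|Df^{-i}\pi^u\|$ are $O(e^{-\chi i/6})$, uniformly on $Y$. It follows that
\[
y\longmapsto\sup_{k\in\Z,\ i\ge0}e^{-\ep|k|}e^{\chi i/8}
\max\bigl\{\|Df^i(f^k(y))\pi^s\|,\ \|Df^{-i}(f^k(y))\pi^u\|\bigr\}
\]
is continuous on $Y$. Its value at $q$ is at most $4C$, so all points of $Y$
close to $q$ belong to $B'$. We take for $w_0$ and $w_m$ a backward and a
forward iterate of $w$ which are sufficiently close to $q$.\epf

\begin{prop}\label{strict}
If $h_{\rm top}(f)<\log2$, then every ergodic measure $\mu$ of positive
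entropy satisfies $h_\mu(f)<H(\rho(\mu))$.
\end{prop}

\pf Write $h=h_\mu(f)$ and $\rho=\rho(\mu)$. By Proposition~\ref{ineq},
$0<\rho<1$. Take the objects given by Lemma~\ref{excursion} and put
$c=\mu(X)$. These stay fixed. Let $\delta>0$ and $0<\sigma<c/2$, and let
$\eta$ be given by Theorem~\ref{katok}(i) for $\delta$ and $c^2/4$.

\medskip
\noindent{\em Real segments.} By ergodicity there are infinitely many $n$
with $\mu(X\cap f^{-n}(X))\ge c^2/2$, and we consider only these. When $n$
is large, the points $y\in X\cap f^{-n}(X)$ which visit $X$ at least $cn/2$
times between times $1$ and $n-1$, and which satisfy
$|\Theta_n(y)-n\rho|\le\delta n$, form a set of measure at least $c^2/4$.
This set contains an $(n,\eta)$-separated set with at least
$e^{n(h-\delta)}$ elements.

Partition $X$ into finitely many sets of diameter less than $\eta/(2C')$.
For large $n$ we can pass to a subset $E$ of the separated set, with
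$\#E\ge e^{n(h-2\delta)}$, such that each of $E$ and $f^n(E)$ lies in a
single set of the partition.

\medskip
\noindent{\em Excursions.} Let $p=\lfloor\sigma n\rfloor\ge1$ and $N=n+pm$.
Choose $y\in E$ and a set $I$ of $p$ times in $[1,n-1]$ at which $y$ visits
$X$. In the sequence $y,f(y),\dots,f^{n-1}(y),y$, insert $w_0,\dots,w_{m-1}$
just before $f^i(y)$ for each $i\in I$. The result is a closed $r'$-chain
for $B'$, of length $N$, made of $p+1$ real orbit segments and $p$
excursions. Let $z=z(y,I)$ be the fixed point of $f^N$ given by
Proposition~\ref{shadow}.

Since $C_0'r'<\delta_0$, the set
\[
Z=\{0\le k<N;\ |\im f^k(z)|>\delta_0\}
\]
meets every excursion and none of the real segments. In particular $z$ is
not real.

\medskip
\noindent{\em The twist of $z$.} Split $\Theta_N(z)$ over the $2p+1$ pieces
and $\Theta_n(y)$ over the $p+1$ real pieces. By (\ref{add}) the total error
is at most $3p$. On each real piece the two contributions differ by at most
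$3$, by Proposition~\ref{segment}(i). Each excursion contributes between $0$
and $m$. Hence $|N\rho(z)-\Theta_n(y)|\le(m+10)p$, and
\begin{equation}\label{twist}
N\,|\rho(z)-\rho|\le\delta n+(2m+10)p .
\end{equation}

\noindent{\em Repetitions.} We claim that at most $4^{pm}$ pairs $(y,I)$
give the same point $z$. The point $z$ determines $Z$. The excursions start
at times in $Z-\{0,\dots,m\}$, a set with at most $2pm$ elements. This
leaves at most $4^{pm}$ possibilities for $I$.

Suppose now that $z(y,I)=z(y',I)$. Then the orbit segments of $y$ and $y'$,
with marked times $I\cup\{0,n\}$, satisfy the hypothesis of
Proposition~\ref{segment}(ii). By the choice of $E$ their distance is less
than $\eta$ at all times from $0$ to $n$. So $y=y'$, which proves the claim.

\medskip
\noindent{\em Counting.} For each $y$ there are at least
$\binom{\lceil cn/2\rceil}{p}\ge(c/2\sigma)^p$ choices of $I$. Since $H$ is
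concave, $H(\rho(z))\le H(\rho)+|H'(\rho)|\,|\rho(z)-\rho|$.
Corollary~\ref{binom} and (\ref{twist}) therefore give
\[
e^{n(h-2\delta)}\Bigl(\frac c{2\sigma}\Bigr)^p4^{-pm}\le
2(N+1)\exp\Bigl(NH(\rho)+|H'(\rho)|\bigl(\delta n+(2m+10)p\bigr)\Bigr).
\]
Take logarithms, divide by $n$, let $n\to\infty$ and then let $\delta\to0$.
We obtain
\[
h+\sigma\log\frac c{2\sigma}\le
H(\rho)+\sigma\bigl(m\log4+mH(\rho)+(2m+10)|H'(\rho)|\bigr).
\]
The numbers $c$ and $m$ do not depend on $\sigma$. Taking $\sigma$ small
gives $h<H(\rho)$.\epf

We now collect what has been proved.

\begin{theorem}[Main Theorem]\label{main}
Let $f=f_{a,b}$ be a real H\'enon map, with $a\in\R$ and $0<|b|\le1$, and
let $F$ be the horseshoe with the same Jacobian.
\begin{description}
\item[(i)] For every non-vertical line $\ell$ and every $n\ge1$, the folding
sequence of $f^n(\ell)$ is obtained from that of the horseshoe by repeatedly
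deleting adjacent opposite folds.
\item[(ii)] There is an injection from the oriented saddles of $f$ to those
of $F$ which commutes with the dynamics and preserves mean twist.
\item[(iii)] If $b>0$, then $h_\mu(f)\le H(\rho(\mu))$ for every invariant
probability measure $\mu$ on $\R^2$.
\item[(iv)] If equality holds in {\rm (iii)} for one measure of positive
entropy, then $h_{\rm top}(f)=\log2$ and every bounded orbit of $f$ in
$\C^2$ is real.
\end{description}
\end{theorem}

\pf Statements (i) and (ii) are Corollary~\ref{cancel} and
Theorem~\ref{saddles}. Entropy and mean twist are both averages over the
ergodic decomposition, and $H$ is concave. So (iii) follows from
Proposition~\ref{ineq}.

If $h_\mu(f)>0$, the ergodic components of positive entropy have positive
total mass. If also $h_{\rm top}(f)<\log2$, Proposition~\ref{strict} makes
the inequality strict for these components, and hence for $\mu$. Together
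with Theorem~\ref{bls} this proves (iv).\epf

\begin{cor}
Let $b>0$ and $h_{\rm top}(f)<\log2$. Every ergodic measure of $f$ with
positive entropy is isomorphic to an invariant measure of the horseshoe with
the same mean twist.
\end{cor}

\pf A non-atomic ergodic system of entropy less than $H(\rho)$ has a
generating partition into two sets of measures $1-\rho$ and $\rho$. This is
Krieger's generator theorem in the form due to Grillenberger and Krengel
\cite{GK}, and it applies by Proposition~\ref{strict}. The resulting measure
on the $2$-shift gives the symbol $1$ frequency $\rho$.\epf

\section{Examples}

Throughout this section $b>0$.

\bigskip
{\bf Example 1}. Take $n=3$. The words in the unimodal order, and their
twists, are
\[
\begin{array}{cccccccc}
000&001&011&010&110&111&101&100\\
0&1&2&1&2&3&2&1
\end{array}
\]
so the folding sequence of the horseshoe is $LLRLLRR$. By
Corollary~\ref{cancel}, the third image of any non-vertical line under any
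of our maps has one of the five folding sequences
\[
LLRLLRR,\qquad LLLRR,\qquad LLRLR,\qquad LLR,\qquad L .
\]
The sequence $LLRLRLR$, for instance, never occurs. It has the seven folds
allowed by the degree, and its twists stay between $0$ and $3$, but it has
four laps of twist $1$ where the horseshoe has three.

\bigskip
{\bf Example 2}. We follow Proposition~\ref{conserve} through the first two
bifurcations, with $n=2$. For $a<-(1+b)^2/4$ the two fixed points of $f$ are
not real. They have mean twist $0$ and weight $1$ each. After the
saddle-node bifurcation their total weight $2$ belongs to the saddle, which
corresponds to the fixed point $\overline0$ of the horseshoe.

The first coordinates of the orbit of period $2$ are the roots of
\[
x^2-(1+b)x+(1+b)^2-a .
\]
For $a<3(1+b)^2/4$ they are complex conjugates, so their imaginary parts
alternate in sign and the mean twist is $1$. When this orbit reaches the
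real plane its weight drops from $2$ to $0$. At the same moment the second
fixed point becomes a saddle with negative eigenvalues and acquires weight
$2$. Thus, before the period doubling, the non-real orbit of period $2$ is
what stands in for the fixed point $\overline1$ of the horseshoe.

For higher periods, Corollary~\ref{binom} says for example that at most
$(n-1)/2$ saddle orbits of period $n$ have an unstable direction making
exactly one full turn per period.

\bigskip
{\bf Example 3}. Let $g(x,y)=(p(x)-by,x)$, where $p$ is a real polynomial of
degree $d\ge2$. Let $Q$ be plus or minus the Chebyshev polynomial of degree
$d$, with the sign of the leading coefficient of $p$. Suppose that $Q$ has
$d_+$ increasing and $d_-$ decreasing laps.

Lemma~\ref{key} holds for $g$ if the entry $-2\re x$ is replaced by
$\im p(x)/\im x$. This function extends continuously to the real axis as
$p'(x)$. Twist is then defined as before, and the proofs of
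Propositions~\ref{faces} and \ref{conserve} do not change. In the latter we
may vary all the coefficients of $p$, as long as the leading one does not
vanish.

In Proposition~\ref{infty}, the limiting arguments $\psi_k$ of the $x_k$
satisfy $\cos\psi_{k+1}=Q(\cos\psi_k)$, and $v_{k+1}/v_k$ has the sign of
$Q'(\cos\psi_k)$. So the $d^n$ arcs correspond to the laps of the $n$-th
iterate of $Q$, and twist counts visits to decreasing laps of $Q$. For the
saddles we deform $p$ linearly to a large positive multiple of $Q$, which
gives a horseshoe with $d$ legs. We conclude that
\[
\binom nj\,d_-^{\,j}\,d_+^{\,n-j}
\]
bounds both the number of laps of $g^n(\ell)$ with twist $j$ and the number
of saddle fixed points of $g^n$ with positive eigenvalues and mean twist
$j/n$. The proof of Proposition~\ref{ineq} then gives
\[
h_\mu(g)\le H(\rho(\mu))+\rho(\mu)\log d_-+(1-\rho(\mu))\log d_+ .
\]

\end{document}
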